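\documentclass[12pt,a4paper,reqno]{article}
\usepackage[a4paper,width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\Mix}{\mathsf{Mix}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}

\begin{document}
\title{Quantitative locality of percolation for transitive graphs}
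\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Among transitive graphs with $p_c<1$, the critical parameter $p_c$ is known to be continuous for the local topology. We give a rate for bond percolation: if two such graphs share their ball of radius $R$, then their critical parameters differ by at most $2\exp(-c\sqrt{\log R})$, where $c>0$ depends only on the degree. No assumption is made on growth. The proof rests on an inequality for two clusters that avoid each other. It also gives a quasi-polynomial bound on the subcritical correlation length, which appears to be new even for $\mathbb Z^3$.
\end{abstract}

\section{Introduction}

Schramm predicted that, once one-dimensional graphs are set aside, the critical probability of a transitive graph can be read up to any prescribed error from a large enough ball. The purpose of this note is to bound the radius that is needed.

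Here is the precise setting. Transitive graphs are assumed to be infinite, simple, connected and locally finite, and percolation means Bernoulli bond percolation. We write $K_x$ for the cluster of $x$, and $B_r$ for the ball of radius $r$ around a fixed vertex $o$. Let $R(\cG,\cH)$ be the supremum of the radii at which the rooted balls of $\cG$ and $\cH$ are isomorphic. Schramm's Locality Conjecture, recorded in \cite{BNP}, states that $p_c(\cG_k)\to p_c(\cG)$ whenever $R(\cG_k,\cG)\to\infty$ and $p_c(\cG_k)<1$ for all $k$. The second hypothesis excludes examples such as cylinders approximating $\mathbb Z^2$.

After the cases of Abelian Cayley graphs \cite{MT} and of uniform exponential growth \cite{Hut}, Contreras, Martineau and Tassion \cite{CMT} settled the case where $\cG$ has polynomial growth. Easo and Hutchcroft \cite{EH} then proved the full conjecture, and Tran and Nguyen \cite{TN} have treated site percolation. The related conjecture that there is no infinite cluster at $p_c<1$ is proved in \cite{OAI}.

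The locality theorems of \cite{CMT,EH,TN} are stated without a rate. A polynomial rate follows from \cite{Hut} for unimodular graphs of uniform exponential growth, but slow growth is much less understood. Already for $\mathbb Z^3$, the best estimates we know of are those of Duminil-Copin, Kozma and Tassion \cite{DKT}. They show that the slab of thickness $R$ has its critical parameter within $C/\sqrt{\log R}$ of $p_c$, and that the correlation length at $p_c\pm\eps$ is at most $\exp(C\eps^{-2})$.

\paragraph{A rate of locality for all transitive graphs}

Our main result is a modulus of continuity for $p_c$ which beats every power of $1/\log R$ and depends on the graphs only through their degree.

\begin{theorem}\label{thm:loc}
For every $\Delta$, there is $c>0$ such that the following holds. Let $\cG$ and $\cH$ be transitive graphs of degree $\Delta$ with $p_c(\cG)<1$ and $p_c(\cH)<1$. If $R(\cG,\cH)\ge R$ for some integer $R\ge1$, then
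\[
|p_c(\cG)-p_c(\cH)|\le 2\exp\big(-c\sqrt{\log R}\big).
\]
\end{theorem}

As observed in \cite{EH}, locality amounts to a subcritical estimate that is uniform in the graph. Ours is the following.

\begin{theorem}\label{thm:tail}
For every $\Delta$, there is $C$ such that every transitive graph of degree $\Delta$ with $p_c<1$ satisfies, for all $0<\eps\le\min(p_c,\frac12)$ and $n\ge1$,
\[
\PP_{p_c-\eps}(|K_o|\ge n)\le 2\exp\Big(-n\,e^{-C\log^2(1/\eps)}\Big).
\]
\end{theorem}

In particular, the susceptibility and the correlation length at $p_c-\eps$ are at most $\exp(C'\log^2(1/\eps))$. The hypothesis $p_c<1$ is used only through the growth bound \eqref{eq:growth} below, which passes to local limits. Our argument is therefore also a new proof of the Locality Conjecture for bond percolation.

\begin{remark}
These results fall short of the expected truth in two ways. First, we expect a rate $R^{-c}$ in Theorem~\ref{thm:loc}, and $\log(1/\eps)$ in place of $\log^2(1/\eps)$ in Theorem~\ref{thm:tail}. The latter would be optimal up to the value of $C$, since the susceptibility is always at least of order $1/\eps$ \cite{AN}. We do not prove this: our argument has about $\log(1/\eps)$ steps, and each of them loses a power of $\eps$. Second, unlike \cite{CMT,TN}, we do not cover site percolation; see the remark in Section~\ref{sec:ineq}.
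\end{remark}

The proof goes as follows. If the tail of $|K_o|$ decays very slowly, then it is almost constant over long ranges of volumes. On such a range, we show that a big cluster with a still bigger one nearby must come close to bigger clusters at many places, so that a tiny sprinkling merges it with them. For a well-chosen $p$, this is rare. It follows that clusters of volume $n$ must fill a sizeable part of a ball of radius about $n^{3/4}$, which is incompatible with \eqref{eq:growth}.

\paragraph{Sharp interfaces}

The main difficulty is that two big clusters could be kept apart by a thick layer of smaller ones. Proposition~\ref{prop:sharp} says that, with decent probability, this does not happen.

Consider a finite graph whose edges are open independently, with probabilities $p_e\in(0,1)$. Fix two distinct vertices $r$ and $g$. Let $\sR$ (red) and $\sB$ (blue) be the vertex sets of their respective clusters.

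\begin{definition}
An event $A\subset\{r\nlr g\}$ is \textbf{monotone} if it contains every configuration $\omega'\in\{r\nlr g\}$ such that $\sR(\omega')\supset\sR(\omega)$ and $\sB(\omega')\supset\sB(\omega)$ for some $\omega\in A$. A set of vertices is \textbf{mixed} if it meets both $\sR$ and $\sB$.
\end{definition}

\begin{proposition}\label{prop:sharp}
Let $k=2^L$ with $L\ge0$, and let $\theta,\delta\in(0,1)$. For $0\le i\le k$, let $S_i$ be a set of vertices and let $z_i\in S_i$ satisfy
\[
\PP(z_i\lr g)\ge\theta\qquad\text{and}\qquad\PP(S_i\nlr g)\le\delta .
\]
Let $\Mix$ be the event that one of the sets $S_i$ or one of the pairs $\{z_{i-1},z_i\}$ is mixed. Then every monotone event $A\subset\{z_0\in\sR,\ z_k\in\sB\}$ satisfies
\[
\PP(A\cap\Mix)\ge(\theta/8)^2\,\big(1-\delta^{1/8}\big)^L\,\PP(A).
\]
\end{proposition}

The point is that $\theta$ is paid only twice, and that the remaining loss is an arbitrarily small power of $k$ when $\delta$ is small, however unlikely $A$ may be.

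The closest antecedent is the treatment of superpolynomial growth in \cite{OAI}. There, a path between two big clusters is repeatedly bisected, each bisection may add a cluster and a connecting edge, and the total cost is controlled by relative entropy. We also bisect and also use entropy, but we obtain a cost per bisection that vanishes with $\delta$. This is what allows us to go down to quadratic growth. The inequality behind Proposition~\ref{prop:sharp} conditions on each of two clusters in turn, as in \cite{BHK}, and computes relative entropy along an exploration, as in \cite{DM}. It belongs to the same family as the three-point inequalities of \cite{GZ,Gla}. Merging clusters that touch at many places by sprinkling is a classical idea; see \cite{DERST} for a recent use.

\subsection*{Organisation of the paper}

Section~\ref{sec:sharp} derives Proposition~\ref{prop:sharp} from a general inequality for finite graphs. Theorems~\ref{thm:loc} and~\ref{thm:tail} are proved in Section~\ref{sec:main}. The general inequality is stated and proved in Section~\ref{sec:ineq}, which is independent of the other sections.

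\section{Sharp interfaces along a path}\label{sec:sharp}

We first show that conditioning on a monotone event leaves few holes in $\sR\cup\sB$. We then locate the interface between the two colours by bisection.

\subsection{Monotone events leave few holes}

In the next lemma, the position of the hole may be random, provided that it can be read from either colour alone.

\begin{lemma}\label{lem:holes}
Let $A$ be monotone and let $F_1,\dots,F_m\subset A$ be events determined by $(\sR,\sB)$. Assume that, for $i\neq j$, a configuration of $F_i$ and a configuration of $F_j$ never have the same $\sR$ and never have the same $\sB$. Assume also that, for each $i$, there is a set $S_i$ with $\PP(S_i\nlr g)\le\delta$ that is disjoint from $\sR\cup\sB$ on $F_i$. Then
\[
\PP(F_1\cup\dots\cup F_m)\le\delta^{1/8}\,\PP(A).
\]
\end{lemma}

\begin{proof}
Apply the forthcoming Proposition~\ref{prop:ineq} to each $F_i$. With the notation introduced there, it gives
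\[
\PP(F_i)\le\tfrac12\delta^{1/8}\big(\PP(F_i^{\sR})+\PP(F_i^{\sB})\big).
\]
The events $F_i^{\sR}$ are contained in $A$ by monotonicity. They are pairwise disjoint because the value of $\sB$ determines $i$. The same holds for the events $F_i^{\sB}$, and it remains to sum over $i$.
\end{proof}

Take $m=1$ and $S_1=\{z\}$. As $1-(1-\theta)^{1/8}\ge\theta/8$, we obtain that for every monotone $A$ and every vertex $z$ with $\PP(z\lr g)\ge\theta$,
\begin{equation}\label{eq:point}
\PP\big(A\cap\{z\in\sR\cup\sB\}\big)\ge\tfrac{\theta}{8}\,\PP(A).
\end{equation}

\subsection{Bisection finds a mixed set}

We now prove Proposition~\ref{prop:sharp}. Call an index $i$ red if $S_i$ meets $\sR$, and blue if $S_i$ meets $\sB$. The dyadic intervals of generation $\ell\le L$ are the $2^\ell$ intervals obtained by halving $[0,k]$ successively $\ell$ times. Say that a dyadic interval is \textbf{good} if it has a red left endpoint and a blue right endpoint, and so does every dyadic interval containing it. Define
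\begin{align*}
A_\ell&=A\cap\big(\Mix\cup\{\text{some interval of generation $\ell$ is good}\}\big)\qquad(0\le\ell\le L),\\
A_{L+1}&=A\cap\big(\Mix\cup\{\text{some interval $[i-1,i]$ is good and has $z_{i-1}\in\sR$}\}\big),\\
A_{L+2}&=A\cap\Mix .
\end{align*}
These events are monotone and nested, and $A_0=A$.

Outside $\Mix$, no index has both colours. There is then at most one good interval in each generation. It can be recovered from $\sR$ alone: start from $[0,k]$, and move to the right half if and only if the midpoint is red. It can likewise be recovered from $\sB$ alone. Hence, if we split $A_\ell\setminus A_{\ell+1}$ according to the good interval of generation $\min(\ell,L)$, the first assumption of Lemma~\ref{lem:holes} is satisfied. We now identify the hole in each case.
\begin{itemize}
\item Let $\ell<L$. On $A_\ell\setminus A_{\ell+1}$, the midpoint $i$ of the good interval has no colour, as otherwise one of the two halves would be good. Thus $S_i$ is disjoint from $\sR\cup\sB$.
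\item On $A_L\setminus A_{L+1}$, let $[i-1,i]$ be the good interval. We have $z_{i-1}\notin\sR$ by definition, and $z_{i-1}\notin\sB$ because $S_{i-1}$ is not mixed.
\item On $A_{L+1}\setminus A_{L+2}$, we have $z_i\notin\sB$ because $\{z_{i-1},z_i\}$ is not mixed, and $z_i\notin\sR$ because $S_i$ is not mixed.
\end{itemize}
Lemma~\ref{lem:holes}, applied to $A_\ell$, yields $\PP(A_{\ell+1})\ge(1-\delta^{1/8})\PP(A_\ell)$ in the first case and $\PP(A_{\ell+1})\ge\frac\theta8\PP(A_\ell)$ in the other two. Multiplying these inequalities concludes the proof. \hfill\qed

\section{Proof of Theorems~\ref{thm:loc} and~\ref{thm:tail}}\label{sec:main}

Let $\cG$ be a transitive graph of degree $\Delta$ with $p_c<1$, and recall that $p_c\ge1/\Delta$. The letter $C$ denotes constants that depend only on $\Delta$ and may change from line to line. Until Section~\ref{sec:end}, we assume that $\eps$ is small enough in terms of $\Delta$.

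By \cite[Corollary~1.5]{TT}, there is a universal constant $c_0>0$ such that a transitive graph with $|B_r|<c_0r^2$ for some $r$ has at most linear growth. Such a graph has infinitely many spheres of bounded size, so its critical parameter is $1$. Therefore
\begin{equation}\label{eq:growth}
|B_r|\ge c_0r^2\qquad\text{for all }r\ge1.
\end{equation}

Given $h>0$, mark each vertex independently with probability $1-e^{-h}$, the marks being coupled monotonically in $h$. Let $\sB_h$ be the union of the clusters that contain a mark; we call these clusters blue. Set
\[
M_p(h)=\PP_p(o\in\sB_h)=\EE_p\big[1-e^{-h|K_o|}\big].
\]
This function is continuous in $p$, non-decreasing in both variables, and concave in $h$. Our goal is to prove that
\begin{equation}\label{eq:goal}
M_{p_c-2\eps}\big(e^{-C\log^2(1/\eps)}\big)\le2\eps .
\end{equation}

For $p<p_c$, we shall use Proposition~\ref{prop:sharp} and \eqref{eq:point} on $\cG$, with $\sR=K_r$ and $\sB=\sB_h$. To justify this, restrict to a large ball and join each vertex to an extra vertex $g$ by an edge that is open when the vertex is marked. All the events we use depend only on $K_r$ and on the trace of $\sB_h$ on a finite set. Since clusters are finite, their probabilities converge as the ball exhausts $\cG$.

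\subsection{Some parameter is stable under sprinkling}

Set $\kappa=10^{-11}$ and $h_j=e^{-\kappa j}$ for $j\ge1$. The function $f(q)=\sum_{j\ge1}M_q(h_j)/(2j^2)$ is continuous and takes values in $[0,1)$. \textbf{From now on, $p$ is a maximiser of $f(q)-q/\eps$ over $q\in[p_c-2\eps,1]$}, and we write $\PP=\PP_p$. Comparing with the left endpoint gives $p\le p_c-\eps$. Comparing with any $q\ge p$ gives
\begin{equation}\label{eq:lip}
M_q(h_j)-M_p(h_j)\le 2j^2(q-p)/\eps\qquad\text{for all }j\ge1.
\end{equation}

The sequence $m_j=M_p(h_j)$ decreases to $0$. It satisfies $m_1\ge\frac12$ and, by concavity, $m_j\ge e^{-\kappa}m_{j-1}$. Call $j\ge2$ a \textbf{drop} if $m_{j-1}-m_j\ge(\eps/j)^2$. All the other indices together lower the sequence by at most $\eps^2$. Hence the first drop has $m_j\ge\eps$. Let $J$ be the last drop with $m_J\ge\eps$. Considering the next drop, we get $e^{-\kappa}(m_J-\eps^2)<\eps$, so that $m_J\le2\eps$. We shall prove that
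\begin{equation}\label{eq:J}
J\le C\log(1/\eps)\log(J/\eps).
\end{equation}
This implies $J\le C\log^2(1/\eps)$, and thus \eqref{eq:goal}.

Set $\xi=\eps/J$. For $j\le J$, we have $m_j\ge\eps\ge\xi$ and $1/h_j\le e^{1/(2\xi)}$. By a \textbf{$u$-sprinkling}, we mean that every edge is given an extra independent chance $u$ of being open. This increases $p$ by at most $u$, so \eqref{eq:lip} gives, for $j\le J$,
\begin{equation}\label{eq:stable}
\PP\big(o\notin\sB_{h_j}\text{, but $o$ is connected to $\sB_{h_j}$ after a $u$-sprinkling}\big)\le u\,\xi^{-2}.
\end{equation}
Let $T_j$ be the number of edges between $K_o$ and $\sB_{h_j}$ if $o\notin\sB_{h_j}$, and $T_j=0$ otherwise. The left-hand side of \eqref{eq:stable} is at least $\EE[1-(1-u)^{T_j}]$. Letting $u$ tend to $0$, we obtain
\begin{equation}\label{eq:touch}
\EE[T_j]\le\xi^{-2}\qquad\text{for all }j\le J .
\end{equation}

Finally, define two volume scales by
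\[
n_j=\xi^{3}/h_j\qquad\text{and}\qquad b_j=\xi^{-7}/h_j .
\]
We have $\PP(o\in\sB_{h_{j-1}},\,|K_o|<n_j)\le n_jh_{j-1}\le\xi^2/2$. Consequently, every drop $j\le J$ satisfies
\begin{equation}\label{eq:drop}
\PP\big(o\notin\sB_{h_j},\ |K_o|\ge n_j\big)\ge\xi^2/2 .
\end{equation}

\subsection{Large sets meet blue clusters}

\begin{lemma}\label{lem:exist}
Let $i\le j\le J$ satisfy $m_j\ge e^{-3\kappa}m_i$. Then every finite set $S$ with $|S|\ge b_i$ satisfies $\PP(S\cap\sB_{h_j}=\emptyset)\le10^{-10}$.
\end{lemma}

\begin{proof}
Write $h=h_i$ and $X=|S\cap\sB_h|/|S|$, so that $\EE X=m_i$. Opening a closed edge or marking an unmarked vertex can change $X$ only by turning one non-blue cluster $K$ blue, and the change is then $|K\cap S|/|S|$. For a given $K$, this is achieved by $|K|$ vertices and by the $T(K)$ edges joining $K$ to $\sB_h$. By the Efron--Stein inequality and transitivity,
\[
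\operatorname{Var}X\le\EE\sum_{K\text{ non-blue}}\frac{|K\cap S|^2}{|S|^2}\big(T(K)+h|K|\big)\le\frac1{|S|}\,\EE\Big[|K_o|\big(T_i+h|K_o|\big)\,;\ o\notin\sB_h\Big].
\]
By \eqref{eq:touch}, the event $|K_o|\le1/(\xi h)$ contributes at most $2\xi^{-3}/h$ to the last expectation. As $T_i\le\Delta|K_o|$, the complementary event contributes at most
\[
(\Delta+1)\sup_{x\ge1/(\xi h)}x^2e^{-hx}=(\Delta+1)(\xi h)^{-2}e^{-1/\xi}\le1/h .
\]
Therefore $\operatorname{Var}X\le\xi^{-4}/(h|S|)\le\xi^3$, and Chebyshev's inequality gives $\PP(X<m_i/2)\le4\xi$.

Now let $X'=|S\cap\sB_{h_j}|/|S|$. Then $X'\le X$ and $\EE[X-X']\le3\kappa m_i$, whence $\PP(X-X'\ge m_i/2)\le6\kappa$. We conclude that $\PP(X'=0)\le4\xi+6\kappa\le10^{-10}$.
\end{proof}

\subsection{Clusters thicken on unimodular graphs}

In this subsection, we prove \eqref{eq:J} when $\cG$ is unimodular, that is, when it satisfies the mass-transport principle \cite[Section~8.2]{LP}.

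Set $t=\xi^{2\Delta}$. Define the \textbf{thickness} $s_j$ as the largest integer $s$ such that
\[
\PP\big(x\lr y,\ |K_x|\le b_j\big)\ge t\qquad\text{whenever }d(x,y)\le s .
\]
The sequence $(s_j)$ is non-decreasing. A given edge forms a cluster with probability $p(1-p)^{2\Delta-2}\ge t$, so $s_1\ge1$. Summing over $y$ gives $t|B_{s_j}|\le b_j$. By \eqref{eq:growth}, it follows that
\begin{equation}\label{eq:thin}
s_j\le\xi^{-C}h_j^{-1/2}.
\end{equation}
The next lemma shows that the thickness grows faster than this as long as $m_j$ is nearly constant.

\begin{lemma}\label{lem:thick}
Let $i<j\le J$ satisfy $m_j\ge e^{-3\kappa}m_i$, and assume that $j$ is a drop. Then
\[
s_j\ge\tfrac12\,\xi^{6\Delta+32}\,(h_i/h_j)^{3/4}\,s_i .
\]
\end{lemma}

\begin{proof}
We may assume that $\xi^{6\Delta+32}(h_i/h_j)^{3/4}\ge1$, since $s_j\ge s_i$. Let $k=2^L$ be the largest power of two not exceeding this number. We prove that $s_j\ge ks_i$. Write $\sB=\sB_{h_j}$, $n=n_j$ and $b=b_i$, and note that $b\le n$ and $k\le e^{1/\xi}$.

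Fix $x$ and $y$ with $d(x,y)\le ks_i$. Choose vertices $x=z_0,z_1,\dots,z_k=y$ such that $d(z_{l-1},z_l)\le s_i$ for every $l$. The main task is to bound the probability $\alpha$ of the event
\[
A=\{x\notin\sB,\ |K_x|\ge n,\ y\in\sB\}.
\]

\medskip
\noindent\textbf{We first define bridges.}
A finite connected graph with degrees at most $\Delta$ and more than $b$ vertices can be partitioned into connected sets with sizes in $[b,2\Delta b]$. Indeed, root a spanning tree, repeatedly detach a minimal descendant subtree with at least $b$ vertices, and add the leftover to the last subtree detached.

Let $\omega'$ be an independent percolation of parameter $p$. Split each cluster of $\omega'$ with more than $b$ vertices according to such a partition, chosen uniformly and independently, and keep the other clusters whole. We call the resulting sets \textbf{pieces}. They are disjoint, they have at most $2\Delta b$ vertices, and their law is automorphism-invariant. A \textbf{bridge} of a non-blue cluster $K$ of the original configuration is a piece that meets both $K$ and $\sB$.

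\medskip
\noindent\textbf{We now find one bridge.}
Let $\sigma$ be the probability that $A$ occurs and some $z_l$ belongs to a bridge of $K_x$. We claim that
\begin{equation}\label{eq:one}
\sigma\ge t\,\xi^5k^{-1/9}\alpha .
\end{equation}
By \eqref{eq:drop} and $b\le n$, each $z_l$ lies in a piece of size at least $b$ with probability at least $t$. By the definition of $s_i$, each pair $\{z_{l-1},z_l\}$ lies within one piece with probability at least $t$. Take $N=\lceil\xi^{-2}/t\rceil$ independent copies of the system of pieces. With probability at least $1-(2k+1)e^{-\xi^{-2}}\ge\frac12$, each of these $2k+1$ events occurs in at least one copy.

Condition on such an outcome of the copies, and let $S_l$ be a piece of size at least $b$ containing $z_l$. By Lemma~\ref{lem:exist}, Proposition~\ref{prop:sharp} applies to $A$ with $r=x$, $\theta=\xi$ and $\delta=10^{-10}$. Since $1-\delta^{1/8}\ge2^{-1/9}$, it gives $\PP(A\cap\Mix)\ge(\xi/8)^2k^{-1/9}\alpha$. On $A\cap\Mix$, some $z_l$ belongs to a bridge of $K_x$ in one of the copies. A union bound over the copies yields $N\sigma\ge\frac12(\xi/8)^2k^{-1/9}\alpha$, which implies \eqref{eq:one}.

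\medskip
\noindent\textbf{Mass transport provides many bridges.}
For a vertex $v$, let $\pi_v$ be the uniform measure on the finite set of sequences $(\gamma_0,\dots,\gamma_k)$ with $\gamma_0=v$ that are images of $(z_0,\dots,z_k)$ under an automorphism. If $K_v$ is non-blue and $|K_v|\ge n$, let $\rho(v)$ be the $\pi_v$-probability that some $\gamma_l$ belongs to a bridge of $K_v$. Otherwise, set $\rho(v)=0$. Let $\bar\rho$ be the average of $\rho$ over $K_o$. By mass transport, $\EE\bar\rho=\EE\rho(o)\ge\sigma$. As $\bar\rho\le1$, we get $\PP(\bar\rho\ge\sigma/2)\ge\sigma/2$.

Let $W$ be the number of bridges of $K_o$, with $W=0$ if $o\in\sB$. Mass transport also gives $\sum_v\pi_v(\gamma_l=w)=1$ for every index $l$ and every vertex $w$. Summing over the vertices $w$ of the bridges, we obtain
\[
\bar\rho\,n\le\sum_{v\in K_o}\rho(v)\le(k+1)\cdot2\Delta b\,W .
\]
Hence
\begin{equation}\label{eq:many}
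\PP(W\ge\nu)\ge\frac\sigma2,\qquad\text{where }\nu=\frac{\sigma n}{8\Delta kb}.
\end{equation}

\medskip
\noindent\textbf{Stability forbids many bridges.}
Conditionally on $(K_o,\sB)$, the edges with no endpoint in $K_o\cup\sB$ form an independent percolation of parameter $p$. We may therefore take $\omega'$ equal to the original configuration on these edges, and sample it afresh elsewhere. Then $\omega'$ is still independent of $(K_o,\sB)$, so \eqref{eq:many} remains true.

Each bridge of $K_o$ contains an $\omega'$-open path from $K_o$ to $\sB$ whose inner vertices avoid $K_o\cup\sB$. All edges of this path, except the first and the last, are open in the original configuration. A $u$-sprinkling thus opens the whole path with probability at least $u^2$. These events are independent for distinct bridges, as pieces are disjoint. If $\nu\ge1$, take $u=\nu^{-1/2}$ in \eqref{eq:stable}. This gives $\frac\sigma2(1-e^{-1})\le\xi^{-2}\nu^{-1/2}$, and hence
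\[
\sigma^2\nu\le16\,\xi^{-4}.
\]
This inequality is trivial if $\nu<1$. Since $b/n=\xi^{-10}h_j/h_i$, it implies $\sigma^3\le\xi^{-15}k\,h_j/h_i$. Combining this with \eqref{eq:one} and the choice of $k$, we get
\[
\alpha^3\le\xi^{-6\Delta-30}\,k^{4/3}\,h_j/h_i\le\xi^{12}.
\]

\medskip
\noindent\textbf{We conclude that $y$ is often in $K_x$.}
Apply \eqref{eq:point} to the monotone event $\{x\notin\sB,\ |K_x|\ge n\}$. Together with \eqref{eq:drop}, this gives
\[
\PP\big(x\notin\sB,\ |K_x|\ge n,\ y\in K_x\cup\sB\big)\ge\xi^3/16 .
\]
The case $y\in\sB$ contributes $\alpha\le\xi^4$, and the case $|K_x|>b_j$ contributes at most $e^{-h_jb_j}=e^{-\xi^{-7}}$. Therefore $\PP(x\lr y,\ |K_x|\le b_j)\ge\xi^4\ge t$, as required.
\end{proof}

We now iterate Lemma~\ref{lem:thick}. Set $j_0=1$. As long as $j_l<J$, let $j_{l+1}$ be the first drop $j>j_l$ such that $j=J$ or $m_j\le e^{-\kappa}m_{j_l}$. As $m_J\ge\eps$, we reach $J$ after $\ell\le1+\kappa^{-1}\log(1/\eps)$ steps. By minimality of $j_{l+1}$,
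\[
m_{j_{l+1}}\ge e^{-\kappa}\big(e^{-\kappa}m_{j_l}-\eps^2\big)\ge e^{-3\kappa}m_{j_l},
\]
so Lemma~\ref{lem:thick} applies at every step. Together with \eqref{eq:thin}, this gives
\[
\xi^{C\ell}\,(h_1/h_J)^{3/4}\le s_J\le\xi^{-C}h_J^{-1/2}.
\]
Taking logarithms, we find $\kappa J\le C\ell\log(1/\xi)$, which yields \eqref{eq:J}.

\subsection{Nonunimodular graphs need a single step}

Assume now that $\cG$ is not unimodular. By \cite[Section~8.2]{LP}, there is an orbit of oriented edges whose out-degree $d^+$ exceeds its in-degree $d^-$. Let $Q$ be the Markov kernel that follows a uniform outgoing edge of this orbit. For every vertex $y$, we have
\begin{equation}\label{eq:column}
\sum_xQ(x,y)=d^-/d^+\le1-1/\Delta .
\end{equation}
Let $k=2^L$ be the smallest power of two above $\Delta\log(16/\eps)$. For each $x$, let $(Z^x_0,\dots,Z^x_k)$ be a $Q$-chain started at $x$, independent of the percolation and of the marks.

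Write $\sB=\sB_{h_J}$ and $A_x=\{o\notin\sB,\ x\in K_o\}$. By \eqref{eq:drop},
\[
\chi:=\sum_x\PP(A_x)=\EE\big[|K_o|\,;\ o\notin\sB\big]\ge\xi^6/h_J .
\]
By \eqref{eq:point}, we have $\sum_x\PP(A_x,\,Z_k^x\in K_o\cup\sB)\ge\eps\chi/8$. By \eqref{eq:column}, we have $\sum_x\PP(A_x,\,Z^x_k\in K_o)\le(1-1/\Delta)^k\chi\le\eps\chi/16$. Hence
\[
\sum_x\PP(A_x,\ Z^x_k\in\sB)\ge\eps\chi/16 .
\]
Condition on the chain, and apply Proposition~\ref{prop:sharp} to $A_x\cap\{Z_k^x\in\sB\}$ with $r=o$, $S_l=\{Z^x_l\}$, $\theta=\eps$ and $\delta=1-\eps$. As singletons are never mixed, we obtain
\[
\sum_x\PP\big(A_x,\ Z^x\text{ uses an edge between $K_o$ and $\sB$}\big)\ge\tfrac12(\eps/8)^{L+3}\chi .
\]
By \eqref{eq:column}, the expected number of times that a given edge is used, summed over $x$, is at most $2k$. The left-hand side is thus at most $2k\,\EE[T_J]\le2k\xi^{-2}$. It follows that $1/h_J\le4k\,\xi^{-8}(8/\eps)^{L+3}$. Since $L\le C\log(1/\eps)$, this gives \eqref{eq:J} again. The proof of \eqref{eq:goal} is now complete.

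\subsection{Conclusion}\label{sec:end}

We use two known inequalities, valid on every transitive graph \cite[Theorems~2 and~3]{Van}. The first is Vanneuville's bound: for $q\in(0,1)$, $h>0$ and $n\ge0$,
\begin{equation}\label{eq:van}
\PP_{q(1-M_q(h))}(|K_o|\ge n)\le\frac{e^{-hn}}{1-M_q(h)} .
\end{equation}
The second is the mean-field bound: $\PP_q(|K_o|=\infty)\ge q-p_c$ for $q\ge p_c$.

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
For $\eps$ small enough, apply \eqref{eq:van} with $q=p_c-2\eps$ and $h=e^{-C\log^2(1/\eps)}$. By \eqref{eq:goal}, we get $\PP_{p_c-4\eps}(|K_o|\ge n)\le2e^{-hn}$. This proves the theorem for small $\eps$. The remaining values follow by monotonicity in the parameter, after increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
We may assume that $p_c(\cH)-p_c(\cG)=2\eps>0$. Set $q=p_c(\cG)+\eps=p_c(\cH)-\eps$. The event $\{|K_o|\ge R\}$ depends only on the ball of radius $R$, so it has the same $\PP_q$-probability on both graphs. The mean-field bound on $\cG$ and Theorem~\ref{thm:tail} on $\cH$ give
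\[
\eps\le\PP_q(|K_o|\ge R)\le2\exp\Big(-R\,e^{-C\log^2(1/\eps)}\Big).
\]
Hence $\log R\le C\log^2(1/\eps)$, that is, $\eps\le\exp(-c\sqrt{\log R})$.
\end{proof}

\section{Two clusters that avoid each other}\label{sec:ineq}

We return to a finite graph with independent edges of parameters $p_e\in(0,1)$, and to the clusters $\sR$ and $\sB$ of two distinct vertices $r$ and $g$. The next proposition says that, if a set $S$ is unlikely to be cut off from both $r$ and $g$, then one gains probability by allowing one of the two clusters to grow.

\begin{proposition}\label{prop:ineq}
Let $S$ be a set of vertices. Let $F$ be an event determined by $(\sR,\sB)$, on which $\sR$, $\sB$ and $S$ are pairwise disjoint. Let $\mathcal F$ be the set of values taken by $(\sR,\sB)$ on $F$, and define
\begin{align*}
F^{\sR}&=\{\sR\supset X\text{ and }\sB=Y\text{ for some }(X,Y)\in\mathcal F\},\\
F^{\sB}&=\{\sR=X\text{ and }\sB\supset Y\text{ for some }(X,Y)\in\mathcal F\}.
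\end{align*}
Then $F^{\sR}$ and $F^{\sB}$ are contained in $\{r\nlr g\}$, and
\[
\PP(F)\le\PP\big(S\nlr\{r,g\}\big)^{1/8}\sqrt{\PP(F^{\sR})\,\PP(F^{\sB})}.
\]
\end{proposition}

\begin{remark}
The analogous statement for site percolation is false, as shown by a single random site adjacent to $r$, $g$ and $S$. What we use about bond percolation is that an edge has only two endpoints.
\end{remark}

\begin{proof}
On $F^{\sR}$ we have $r\notin\sB$, and on $F^{\sB}$ we have $g\notin\sR$, which gives the first assertion. Assume that $\PP(F)>0$ and set $\QQ=\PP(\,\cdot\mid F)$.

For $q\in[0,1]$, let $\psi_e(q)$ be the relative entropy of the Bernoulli law of parameter $p_e(1-q)$ with respect to that of parameter $p_e$. This function is convex, with $\psi_e(0)=\psi_e'(0)=0$ and
\[
\frac{\psi_e(q)}{q^2}=\int_0^1(1-v)\,\psi_e''(vq)\,dv=\int_0^1\frac{p_e(1-v)}{1-vq}\,dv+\int_0^1\frac{p_e^2(1-v)}{1-p_e+p_evq}\,dv .
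\]
The first integral on the right lies in $[p_e/2,p_e]$, and the second decreases with $q$. Hence $\psi_e(q)\le8\psi_e(q/2)$. By convexity, whenever $q+q'\le1$,
\begin{equation}\label{eq:psi}
\psi_e(q+q')\le4\psi_e(q)+4\psi_e(q').
\end{equation}

\medskip
\noindent\textbf{We first explore from $S$.}
Order the edges. At each step, reveal the first unrevealed edge having an endpoint that belongs to $S$ or is joined to $S$ by revealed open edges. Stop when there is no such edge. Let $e_1,\dots,e_\tau$ be the revealed edges, let $\Xi_l$ be the record of the first $l$ steps, and let $\Xi$ be the full record. The event $\{l\le\tau\}$ and the edge $e_l$ are determined by $\Xi_{l-1}$.

Say that an edge \emph{touches} a set if it has an endpoint in that set. On $F$, each $e_l$ has an endpoint outside $\sR\cup\sB$. It therefore touches at most one of $\sR$ and $\sB$, and is closed if it touches one. Under $\QQ$ and given $(\sR,\sB)$, the edges touching neither set are independent with their original parameters. Thus
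\begin{equation}\label{eq:markov}
\QQ(e_l\text{ is open}\mid\Xi_{l-1},\sR,\sB)=p_{e_l}\big(1-\mathbf 1_{\{e_l\text{ touches }\sR\}}-\mathbf 1_{\{e_l\text{ touches }\sB\}}\big).
\end{equation}
Set $q_l^{\sR}=\QQ(e_l\text{ touches }\sR\mid\Xi_{l-1})$, and define $q_l^{\sB}$ similarly. By \eqref{eq:markov} and the chain rule, the relative entropy of the law of $\Xi$ under $\QQ$ with respect to its law under $\PP$ equals $\EE_\QQ\sum_{l\le\tau}\psi_{e_l}(q_l^{\sR}+q_l^{\sB})$. The event $\{S\nlr\{r,g\}\}$ is determined by $\Xi$ and has $\QQ$-probability $1$, so this relative entropy is at least $-\log\PP(S\nlr\{r,g\})$. By \eqref{eq:psi},
\begin{equation}\label{eq:lower}
\log\frac1{\PP(S\nlr\{r,g\})}\le4\,\EE_\QQ\sum_{l\le\tau}\psi_{e_l}(q_l^{\sR})+4\,\EE_\QQ\sum_{l\le\tau}\psi_{e_l}(q_l^{\sB}).
\end{equation}

\medskip
\noindent\textbf{We then repeat the exploration with $\sB$ frozen.}
For a set $Y$ with $\QQ(\sB=Y)>0$, let $\PP_Y$ and $\QQ_Y$ denote $\PP$ and $\QQ$ conditioned on $\sB=Y$. Let $H(Y)$ be the relative entropy of the law of $\Xi$ under $\QQ_Y$ with respect to its law under $\PP_Y$.

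An edge $e_l$ touching $Y$ is closed under both measures and cannot touch $\sR$ under $\QQ_Y$. Any other edge $e_l$ is open with conditional probability $p_{e_l}$ under $\PP_Y$. So \eqref{eq:markov} and the chain rule give
\[
H(Y)=\EE_{\QQ_Y}\sum_{l\le\tau}\psi_{e_l}\big(\QQ_Y(e_l\text{ touches }\sR\mid\Xi_{l-1})\big).
\]
Averaging over $Y$ and using the convexity of $\psi_e$, we get
\begin{equation}\label{eq:jensen}
\EE_\QQ\sum_{l\le\tau}\psi_{e_l}(q_l^{\sR})\le\EE_\QQ[H(\sB)].
\end{equation}

It remains to bound $H(Y)$. Fix a record $\zeta$ with $\QQ_Y(\Xi=\zeta)>0$, and let $D$ be the set of vertices connected to $S$ in $\zeta$. Let $E$ be the event that the cluster $X$ of $r$, in the graph with $Y\cup D$ removed, satisfies $(X,Y)\in\mathcal F$. This event depends only on edges that touch neither $Y$ nor $D$, so it is independent of $\{\Xi=\zeta\}$ under $\PP_Y$. On $\{\sB=Y,\,\Xi=\zeta\}$, it coincides with $F$. On $\{\sB=Y\}$, it implies $F^{\sR}$, whatever the states of the edges touching $D$. Therefore
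\[
\frac{\QQ_Y(\Xi=\zeta)}{\PP_Y(\Xi=\zeta)}=\frac{\PP_Y(F\mid\Xi=\zeta)}{\PP_Y(F)}=\frac{\PP_Y(E)}{\PP_Y(F)}\le\frac{\PP_Y(F^{\sR})}{\PP_Y(F)} .
\]
Hence $H(Y)\le\log\big(\PP_Y(F^{\sR})/\PP_Y(F)\big)$. As $\QQ(\sB=Y)=\PP(\sB=Y)\PP_Y(F)/\PP(F)$, Jensen's inequality yields
\[
\EE_\QQ[H(\sB)]\le\log\sum_Y\frac{\PP(\sB=Y)\,\PP_Y(F^{\sR})}{\PP(F)}\le\log\frac{\PP(F^{\sR})}{\PP(F)} .
\]
By \eqref{eq:jensen}, the first expectation in \eqref{eq:lower} is at most $\log(\PP(F^{\sR})/\PP(F))$. Exchanging the colours, the second is at most $\log(\PP(F^{\sB})/\PP(F))$. Thus
\[
\log\frac1{\PP(S\nlr\{r,g\})}\le4\log\frac{\PP(F^{\sR})\,\PP(F^{\sB})}{\PP(F)^2},
\]
which is the desired inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} M.~Aizenman and C.~M.~Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36, 1984.

\bibitem{BNP} I.~Benjamini, A.~Nachmias and Y.~Peres. Is the critical percolation probability local? \emph{Probab. Theory Related Fields} 149, 2011.

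\bibitem{BHK} J.~van den Berg, O.~H\"aggstr\"om and J.~Kahn. Some conditional correlation inequalities for percolation and related processes. \emph{Random Structures Algorithms} 29, 2006.

\bibitem{CMT} D.~Contreras, S.~Martineau and V.~Tassion. Locality of percolation for graphs with polynomial growth. arXiv:2205.10253, 2022.

\bibitem{DM} V.~Dewan and S.~Muirhead. Upper bounds on the one-arm exponent for dependent percolation models. \emph{Probab. Theory Related Fields} 185, 2023.

\bibitem{DERST} S.~Diskin, P.~Easo, R.~R.~Radhakrishnan, B.~Sudakov and V.~Tassion. Supercritical sharpness of percolation. arXiv:2603.03257, 2026.

\bibitem{DKT} H.~Duminil-Copin, G.~Kozma and V.~Tassion. Upper bounds on the percolation correlation length. In \emph{In and Out of Equilibrium 3}, Birkh\"auser, 2021.

\bibitem{EH} P.~Easo and T.~Hutchcroft. The critical percolation probability is local. arXiv:2310.10983, 2023.

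\bibitem{Gla} N.~Gladkov. Percolation inequalities and decision trees. arXiv:2408.08457, 2024.

\bibitem{GZ} N.~Gladkov and A.~Zimin. Bond percolation does not simulate site percolation. arXiv:2404.08873, 2024.

\bibitem{Hut} T.~Hutchcroft. Locality of the critical probability for transitive graphs of exponential growth. \emph{Ann. Probab.} 48, 2020.

\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{MT} S.~Martineau and V.~Tassion. Locality of percolation for Abelian Cayley graphs. \emph{Ann. Probab.} 45, 2017.

\bibitem{OAI} OpenAI. No percolation at criticality on quasi-transitive graphs. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{TT} R.~Tessera and M.~Tointon. A finitary structure theorem for vertex-transitive graphs of polynomial growth. \emph{Combinatorica} 41, 2021.

\bibitem{TN} T.~Tran and T.~M.~Nguyen. Locality of Bernoulli site percolation on transitive graphs. arXiv:2609.07026, 2026.

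\bibitem{Van} H.~Vanneuville. Exponential decay of the volume for Bernoulli percolation: a proof via stochastic comparison. arXiv:2304.12110, 2023.

\end{thebibliography}

\end{document}
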